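# Smoluchowski's Equation with the Brownian Kernel: Eternal Solutions, Limit Laws and Domains of Attraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the scaling dynamics of Smoluchowski's coagulation equation with the Brownian kernel. The solutions defined for all positive times correspond, bijectively and bicontinuously, to the finite measures on $[0,\infty]$. The normalized size distribution has a scaling limit if and only if the initial tail is regularly varying with an index $\rho\in[1/3,1]$. For $\rho>1/3$ the limit is a self-similar profile, unique up to dilation. For $\rho=1/3$ it is the Fréchet law, and the number of clusters decays faster than $1/t$. Other data generate periodic and dense orbits. The proofs rest on a Lyapunov functional for pairs of solutions and require no smallness.

## 1. Introduction

Smoluchowski [21] modelled the aggregation of diffusing spheres by the system
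$$\frac{df_i}{dt}=\frac12\sum_{j=1}^{i-1}K(i-j,j)f_{i-j}f_j-\sum_{j=1}^\infty K(i,j)f_if_j,\qquad i\ge1,\tag{1.1}$$
where $f_i$ is the concentration of clusters of mass $i$ and
$$K(x,y)=(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3}).\tag{1.2}$$
Banasiak, Joel and Shindin [2] coupled general coagulation rates to growth, decay, sedimentation and fragmentation. They obtained global classical solutions when the linear processes dominate, and explored the long-time behaviour numerically. Here we take up the long-time problem in the opposite regime, where coagulation dominates. There is then no nonzero steady state, and the question, going back to Friedlander and Wang [11], is which shapes the size distribution can approach after rescaling.

For the solvable kernels the answer is known. Menon and Pego found all scaling limits and their domains of attraction [14]. Building on Bertoin [3], they also described all *eternal* solutions, which for the constant kernel are those defined for every $\log t\in\mathbb R$ [15]. These results use closed equations for the Laplace transform.

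The published theory for (1.2) is much less complete. Self-similar profiles exist, both with finite mass [9, 10] and with tails of index $\rho\in(1/3,1)$ [16], and there is a partial uniqueness result [6]. Full uniqueness of profiles has been proved for small perturbations of the constant kernel [17, 22] and for special kernels such as inverse power laws [12]. Convergence has been proved for small bounded perturbations of the constant kernel [7]. None of these uniqueness or convergence theorems covers (1.2).

The main aim of this paper is to obtain the whole Menon–Pego classification for the kernel (1.2), in the discrete and continuous cases together. We prove three things.

1. The equation is well posed for every finite measure on $[0,\infty]$, and every eternal solution arises in this way (Theorem 3.4). An atom at $0$ represents dust. An atom at $\infty$ acts as sedimentation with a rate proportional to $x^{-1/3}$.
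2. A scaling limit exists exactly when the initial tail is regularly varying with index $\rho\in[1/3,1]$, and the limit depends only on $\rho$ (Theorem 4.4). Data of finite mass have $\rho=1$. The endpoint $\rho=1/3$ gives a limit law that is not a self-similar solution and has no analogue for the constant kernel.
3. There are periodic orbits, and there is a solution of (1.1) whose rescalings approximate every eternal solution (Theorem 4.7).

The key tool is the functional (3.4), a weighted $L^2$ distance between Laplace transforms whose weight depends on the two solutions. Contraction in Laplace norms for solvable kernels is due to Cañizo, Lods and Throm [5], and Lyapunov functionals for the constant kernel appear in [13]. Cañizo and Mischler [6] expressed the coagulation operator through fractional derivatives. The use of Bernstein functions, compactified measures and regular variation follows [14, 15].

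Section 2 sets up the state space and the a priori estimates. Section 3 proves well-posedness, and Section 4 treats the long-time dynamics.

## 2. Preliminaries

### 2.1. The state space

Throughout,
$$a=\tfrac13,\qquad e_q(x)=1-e^{-qx},\qquad m(x)=\min(x,x^a),\qquad M_b(f)=\int x^bf(dx).$$
We put $c_b=b/\Gamma(1-b)$, so that $q^b=c_b\int_0^\infty e_q(x)x^{-1-b}dx$ for $0<b<1$. Primes denote derivatives in the Laplace variable.

A *state* is a triple $\mu=(\alpha,f,\gamma)$, where $\alpha,\gamma\ge0$ and $f$ is a nonnegative measure on $(0,\infty)$ with $\int mf<\infty$. We identify it with the finite measure $\alpha\delta_0+mf+\gamma\delta_\infty$ on $[0,\infty]$ and write $\|\mu\|$ for its total mass. The set $\mathcal M$ of states carries the weak topology. Thus $\|\cdot\|$ is continuous and bounded sets are relatively compact.

The *transforms* of $\mu$ are the nondecreasing concave functions
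$$\phi(q)=\alpha q+\int e_qf,\qquad\phi_+(q)=\gamma+\int x^ae_qf,\qquad\phi_-(q)=\int x^{-a}e_qf.\tag{2.1}$$
The first two depend continuously on $\mu$. They determine it, because $\phi'$ is the Laplace transform of $\alpha\delta_0+xf$ and $\gamma=\phi_+(0+)$. Hence, on bounded sets, weak convergence is equivalent to pointwise convergence of $\phi$ and $\phi_+$.

The inequality $e_q(x)\le(qx)^b$, $0\le b\le1$, gives
$$\tfrac12\|\mu\|\le\phi(1)+\phi_+(1)\le2\|\mu\|,\qquad\phi\le\|\mu\|(q^{1/3}+q),\qquad\phi_+\le\|\mu\|(1+q^{2/3}).\tag{2.2}$$
If $\alpha=0$, Hölder's inequality gives
$$\phi^2\le\phi_+\phi_-,\qquad\phi_-\le\phi^{2/3}(qM_0)^{1/3}\le q^{1/3}M_0,\qquad\phi_-\le\|\mu\|q^{2/3}+\|\mu\|^{2/3}M_0^{1/3}q,\tag{2.3}$$
where for the last bound the integral is split at $x=1$. By Fubini's theorem,
$$\int_{x>L}x^af\le C\int_0^{1/L}\phi(q)\,q^{-1-a}dq,\qquad\int_0^1\phi(q)\,q^{-1-a}dq\le C\|\mu\|.\tag{2.4}$$
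In particular, no state has $\phi(q)=cq^\rho$ with $c>0$ and $\rho\le1/3$.

Sizes $x\le\varepsilon$ contribute at most $q\varepsilon^{2/3}M_0$ to $\phi_-$. So $\phi_-$ also converges along convergent sequences of states with $\alpha=0$ and bounded $M_0$.

**Definition 2.1.** A *solution* is a family $\mu_t=(0,f_t,\gamma)$, $t>0$, with $\gamma$ independent of $t$, such that $\phi_\pm(t,1)$ are locally bounded on $(0,\infty)$ and, for every $q>0$, the function $\phi(\cdot,q)$ is locally absolutely continuous and satisfies
$$\partial_t\phi=-\phi^2-\phi_+\phi_-.\tag{2.5}$$
Its *initial state* is $\mu_0=\lim_{t\downarrow0}\mu_t$, if this limit exists.

Write $\Delta\psi=\psi(x+y)-\psi(x)-\psi(y)$. Since $K=2+(x/y)^a+(y/x)^a$ and $\Delta e_q=-e_q(x)e_q(y)$, equation (2.5) is the identity
$$\frac d{dt}\int\psi f_t=\frac12\iint K\,\Delta\psi\,f_tf_t-\gamma\int x^{-a}\psi f_t\tag{2.6}$$
for $\psi=e_q$. For $\gamma=0$ this is the usual weak form of Smoluchowski's equation. For $\gamma>0$ it includes sedimentation.

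Let $D_\lambda f$ be the image of $f$ under $x\mapsto\lambda x$, and put $D_\lambda\mu=(\lambda\alpha,D_\lambda f,\lambda^a\gamma)$. The transforms of $D_\lambda\mu$ are $\phi(\lambda q)$ and $\lambda^{\pm a}\phi_\pm(\lambda q)$, and $\|D_\lambda\mu\|$ lies between $\lambda\|\mu\|$ and $\lambda^a\|\mu\|$. If $\mu$ is a solution, then so is
$$\mu^{T,s}_t=TD_{1/s}\,\mu_{Tt},\qquad T,s>0.$$

### 2.2. A priori estimates

**Lemma 2.2.** *Every solution satisfies $M_0(f_t)\le1/(2t)$. The function $\phi_+(\cdot,q)$ is locally Lipschitz, and*
$$-2\phi\phi_+\le\partial_t\phi_+\le\frac4{3q}\phi_-^2.\tag{2.7}$$
*Moreover,*
$$\int e^{-qx}f_t(dx)\cdot\int_{t/2}^t\phi_+(t',1)\,dt'\le\frac{q^{-a}}t.\tag{2.8}$$

*Proof.* (a) By (2.3), $\partial_t\phi\le-2\phi^2$. Hence $\phi\le1/(2t)$, and we let $q\to\infty$.

(b) Put $\beta_n(x)=c_a\int_{1/n}^ne_\eta(x)\eta^{-1-a}d\eta$. Since $e_\eta e_q=e_\eta+e_q-e_{\eta+q}$, identity (2.6) holds for $\psi=\beta_ne_q$. For any function $\beta$,
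$$\begin{aligned}\Delta(\beta e_q)={}&e_q(x)e^{-qy}[\beta(x+y)-\beta(x)]+e_q(y)e^{-qx}[\beta(x+y)-\beta(y)]\\&-e_q(x)e_q(y)[\beta(x)+\beta(y)-\beta(x+y)].\end{aligned}$$
For $\beta=\beta_n$ the three brackets are nonnegative and increase to those of $\beta(x)=x^a$.

Let $X=x^a$, $Y=y^a$ and $Z=(x+y)^a$. Then $K=(X+Y)^2/(XY)$ and $Z\ge\max(X,Y)$, so
$$K(X+Y-Z)\le K\min(X,Y)\le2(X+Y),\qquad K(Z-X)\le\frac{KY^3}{X^2+XY+Y^2}\le\frac{4Y^2}{3X}.$$
The negative terms in (2.6) therefore total at most $2\phi(\phi_+-\gamma)+\gamma\phi\le2\phi\phi_+$. The positive terms total at most $\frac43\phi_-\int y^{2/3}e^{-qy}f\le\frac4{3q}\phi_-^2$. Monotone convergence gives (2.7).

(c) The right side of (2.5) is nonincreasing in $q$. Hence $\int e^{-qx}f_t=\phi(t,\infty)-\phi(t,q)$ is nonincreasing in $t$, and it is at most $q^{-a}M_{-a}(f_{t'})$ for every $t'\le t$. Integrating (2.5) and letting $q\to\infty$ gives $\int_{t/2}^t\phi_+(t',1)M_{-a}(f_{t'})\,dt'\le1/t$. These two facts prove (2.8). ∎

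It follows that $t\mapsto\mu_t$ is continuous and that $\phi$ is $C^1$. By (2.7), a solution with a nonzero initial state has $\phi_+(t,1)>0$ for all $t>0$.

**Lemma 2.3.** *Let $\mu$ be a solution with $\liminf_{t\downarrow0}\|\mu_t\|\le R$. For $0<t\le T$, with $C=C(R,T)$, we have $\|\mu_t\|\le C$ and*
$$\phi\le C(q^{1/3}+q),\qquad\phi_+\le C(1+q^{2/3}),\qquad\phi_-\le C(q^{2/3}+q)\,t^{-1/3},\tag{2.9}$$
$$|\partial_t\phi|\le C(q^{2/3}+q^{5/3})\,t^{-1/3},\qquad|\partial_t\phi_+|\le C(q^{1/3}+q^{5/3})\,t^{-2/3}.\tag{2.10}$$
*The solution has an initial state, whose atom at infinity is $\gamma$.*

*Proof.* Since $\phi$ is nonincreasing in $t$, (2.2) gives the first bound in (2.9). Then $\phi_-(t,1)\le Ct^{-1/3}$ by (2.3), so (2.7) bounds $\phi_+(t,1)$ and hence $\|\mu_t\|$. The other bounds follow from (2.2), (2.3), (2.5) and (2.7).

The bounds (2.10) are integrable at $t=0$, so $\mu_0$ exists. They vanish as $q\to0$, so $\phi_+(0,0+)=\gamma$. ∎

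**Lemma 2.4.** *Let $\mu^n$ be solutions with initial states $\mu_0^n$.*

*(i) If $\mu_0^n\to\mu_0$, then a subsequence converges at every $t>0$ to a solution with initial state $\mu_0$.*

*(ii) If $\|\mu_0^n\|\to\infty$, then $\|\mu_t^n\|\to\infty$ and $\int e^{-x}f^n_t\to0$ for every $t>0$.*

*Proof.* (i) By Lemma 2.3 the states are bounded, and $\phi^n,\phi_+^n$ are equicontinuous in time up to $t=0$. So a subsequence converges at every $t\ge0$. The limit inherits $\phi\le1/(2t)$ and the integrated form of (2.10). Hence it has $\alpha=0$ for $t>0$, a constant $\gamma$, and initial state $\mu_0$. Finally $\phi_-^n\to\phi_-$, and (2.5) passes to the limit by (2.9).

(ii) Choose $\lambda_n\to0$ with $\|D_{\lambda_n}\mu_0^n\|=1$. Every subsequence has a further one along which $D_{\lambda_n}\mu^n$ converges to a solution with a nonzero initial state. Thus $\lambda_n^a\phi_+^n(t,\lambda_n)$ has a positive limit, and $\phi_+^n(t,1)\to\infty$. Applying (2.8) to $D_{\lambda_n}\mu^n$ with $q=1/\lambda_n$ gives $\int e^{-x}f_t^n\le C\lambda_n^a$. ∎

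## 3. Global well-posedness

### 3.1. Uniqueness

We fix
$$\theta=\tfrac{21}{25},\qquad\sigma=2\theta-a=\tfrac{101}{75}>\tfrac43.$$
The first lemma says that multiplying a measure by $x^{1/3}$ is a positive operation for a large family of $L^2$ products of Laplace transforms.

**Lemma 3.1.** *Let $h$ be a signed measure with $\int m|h|<\infty$, and put $u(q)=\int e_qh$ and $u_+(q)=\int x^ae_qh$. Let $r\ge0$ be nondecreasing, with $r(q)/q$ nonincreasing. Assume that $|u|+|qu'|\le Cq^\theta$ and $\int_0^\infty r|u|q^{-1-\theta}dq<\infty$. Then $|u_+|\le C'q^{\theta-a}$ and*
$$\int_0^\infty r\,u\,u_+\,q^{-1-\sigma}dq\ge0.$$

*Proof.* (a) Set $k(v)=(v-1)^{-1-a}-v^{-1-a}>0$ for $v>1$, and $\Xi(q)=\int_0^qu(\eta)\eta^{-1-a}d\eta$. Rearranging $x^ae_q=c_a\int_0^\infty(e_\eta+e_q-e_{q+\eta})\eta^{-1-a}d\eta$ and integrating against $h$ gives
$$\frac{u_+(q)}{c_a}=\Xi(q)+q^{-a}\Big[\frac{u(q)}a+\int_1^\infty\big(u(q)-u(qv)\big)k(v)\,dv\Big].\tag{3.1}$$
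Write $u=q^\theta w$, so that $w$ and $qw'$ are bounded. The bracket equals
$$q^\theta\Big[Lw(q)+\int_1^\infty v^\theta k(v)\big(w(q)-w(qv)\big)dv\Big],\qquad L=\frac1a-\int_1^\infty(v^\theta-1)k(v)\,dv.$$
This gives the bound on $u_+$. It also shows that the integral in the statement, divided by $c_a$, equals
$$\int_0^\infty rq^{a-\sigma}\,\Xi\,\Xi'\,dq+L\int_0^\infty rw^2\frac{dq}q+\int_1^\infty v^\theta k(v)\int_0^\infty r(q)w(q)\big(w(q)-w(qv)\big)\frac{dq}q\,dv.$$
All these integrals converge absolutely. We show that each term is nonnegative.

(b) Since $\sigma>1+a$, the function $rq^{a-\sigma}$ decreases to zero. Its superlevel sets are intervals $(0,q_\ell)$. So the first term equals $\frac12\int_0^\infty\Xi(q_\ell)^2d\ell\ge0$.

(c) Since $r$ is nondecreasing,
$$\int r(q)w(q)w(qv)\frac{dq}q\le\frac12\int\big(r(q)+r(q/v)\big)w(q)^2\frac{dq}q\le\int rw^2\frac{dq}q.$$
So the third term is nonnegative.

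(d) To evaluate $L$, apply (3.1) to $h=c_\theta x^{-1-\theta}dx$, for which $u=q^\theta$ and $u_+=(c_\theta/c_{\theta-a})q^{\theta-a}$. With $\mathrm B$ the beta function, this yields
$$L=\frac{\theta(1-\theta)\,\mathrm B(1+a-\theta,1-a)-a}{a(\theta-a)}.$$
For $x,y\in(0,1]$, integrating $(t^{x-1}-1)((1-t)^{y-1}-1)\ge0$ gives $\mathrm B(x,y)\ge\frac1x+\frac1y-1$. Here $1+a-\theta<\frac12$, so the beta value exceeds $\frac52$. Since $\frac52\theta(1-\theta)=0.336>\frac13$, we get $L>0$. ∎

Now let $\mu^1,\mu^2$ be two solutions with the same initial state, and hence the same $\gamma$. In the rest of this subsection, $\phi,\phi_\pm$ denote the transforms of their average $(0,f,\gamma)$, and $\delta,\delta_\pm$ denote the differences of their transforms. Then $\delta(0,q)=0$ and
$$\partial_t\delta=-2\phi\,\delta-\phi_+\delta_--\phi_-\delta_+.\tag{3.2}$$

**Lemma 3.2.** *For $0<t\le T$ and $0<q\le1$,*
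$$|\delta|\le Cq^{14/15},\qquad|q\delta'|\le Cq^\theta,\qquad|\delta_-|+|q\delta_-'|\le Cq^{14/15}t^{-1/3}.\tag{3.3}$$

*Proof.* (a) The inequality $y^ne^{-y}\le n!(1-e^{-y})$ gives $|q^n\delta^{(n)}|\le2\,n!\,\phi$. On $[1,2]$ we have the Landau–Kolmogorov inequality in the supremum norm,
$$\|v'\|\le C_n\big(\|v\|+\|v\|^{1-1/n}\|v^{(n)}\|^{1/n}\big).$$
Apply it to $v(y)=\delta(t,qy)$ with $n$ large. It shows that a bound $|\delta|\le Cq^p$ on $(0,1]$ implies $|q\delta'|\le Cq^{p'}$ there for every $p'<p$.

(b) By (2.10), $|\delta|\le Cq^{2/3}$ for $q\le1$, so $|q\delta'|\le Cq^{3/5}$. For $\eta\ge1$ we use $|\delta'(\eta)|\le2\phi(\eta)/\eta$. Altogether,
$$|\delta'(\eta)|\le C\big(\eta^{-2/5}+\min(1,1/(t\eta))\big),\qquad\eta>0.$$
For $q\le1$ this gives $|\delta(q)-\delta(qv)|\le Cq^{3/5}(v-1)$, so (3.1) yields $|\delta_+|\le Cq^{4/15}$. Also
$$|\delta_-'(q)|=\frac1{\Gamma(a)}\Big|\int_0^\infty\eta^{a-1}\delta'(q+\eta)\,d\eta\Big|\le C(q^{-1/15}+t^{-1/3}),$$
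which proves the last estimate in (3.3).

(c) Inserting these bounds and (2.9) into (3.2) gives $|\partial_t\delta|\le Cq^{14/15}t^{-1/3}$. We integrate in time and apply (a) once more, using $\theta<14/15$. ∎

**Theorem 3.3.** *Two solutions with the same initial state coincide.*

*Proof.* We show that
$$\mathcal N(t)=\int_0^\infty\frac{\delta(t,q)^2}{W(t,q)}\,q^{-1-\sigma}dq,\qquad W=1+\phi_+,\tag{3.4}$$
is nonincreasing and tends to $0$ as $t\downarrow0$.

(a) By (2.7),
$$\partial_tW\ge-(\phi^1\phi^1_++\phi^2\phi_+^2)\ge-4\phi W,$$
where the superscripts label the two solutions. The damping term in (3.2) compensates exactly for this loss. Thus, with $r_\pm=\phi_\pm/W$,
$$\partial_t\frac{\delta^2}W\le-2r_+\delta\,\delta_--2r_-\delta\,\delta_+.\tag{3.5}$$

(b) Both $r_\pm/q$ are nonincreasing in $q$, and $r_+$ is nondecreasing. To see that $r_-$ is nondecreasing, put $\omega(x)=x/(e^{qx}-1)$, a decreasing function. Then
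$$\phi_-'W-\phi_-W'=(1+\gamma)\phi_-'+\frac12\iint e_q(x)e_q(y)\Big[\Big(\frac yx\Big)^a-\Big(\frac xy\Big)^a\Big]\big(\omega(x)-\omega(y)\big)ff\ge0.$$

(c) We apply Lemma 3.1 twice:

- with $h=f^1_t-f^2_t$ and $r=r_-$, so that $u=\delta$ and $u_+=\delta_+$;
- with $h=x^{-a}(f^1_t-f^2_t)$ and $r=r_+$, so that $u=\delta_-$ and $u_+=\delta$.

The hypotheses hold uniformly on compact subintervals of $(0,T]$. For $q\le1$ this follows from (3.3). For $q\ge1$ it follows from
$$|\delta|+|q\delta'|\le2/t,\qquad|\delta_-|+|q\delta_-'|\le2q^a/t,\qquad r_-\le q^a/t,\qquad r_+\le1.$$
Integrating (3.5) in $t$, and then against $q^{-1-\sigma}dq$, shows that $\mathcal N$ is nonincreasing.

(d) As $t\downarrow0$, the integrand of (3.4) tends to $0$ pointwise. For $q\le1$ it is dominated by $Cq^{28/15-1-\sigma}$. For $q\ge1$, (2.9) and (2.10) give $|\delta|\le C\min(q,q^{5/3}t^{2/3})\le Cq^{3/2}t^{1/2}$. Using (2.3) and $|\delta|\le2\phi$, we obtain
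$$\frac{\delta^2}W\le\frac{\delta^2\phi_-}{\phi^2}\le C|\delta|^{2/3}\Big(\frac qt\Big)^{1/3}\le Cq^{4/3}.$$
Since $\frac43<\sigma<\frac{28}{15}$, dominated convergence gives $\mathcal N(0+)=0$. Hence $\delta\equiv0$. ∎

### 3.2. Existence and continuous dependence

**Theorem 3.4.** *Every solution has an initial state, and every $\mu_0\in\mathcal M$ is the initial state of exactly one solution. Moreover, $\mu^n_0\to\mu_0$ if and only if $\mu_t^n\to\mu_t$ for all $t>0$.*

*Proof.* (a) Let $\mu$ be a solution. The shifted solutions $t\mapsto\mu_{\tau+t}$ are bounded at $t=1$ as $\tau\downarrow0$. By Lemma 2.4(ii), $\|\mu_\tau\|$ stays bounded, and Lemma 2.3 provides the initial state.

(b) Ball and Carr [1] proved that if $K(i,j)\le C(i+j)$, then (1.1) has a global nonnegative solution of bounded mass for every nonnegative datum of finite mass. Since $K(i,j)\le4(ij)^{1/3}$, we may sum (1.1) against $e_q(i)$, so $\sum_if_i(t)\delta_i$ satisfies Definition 2.1.

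After dilation, this gives a solution for every finite sum of atoms at positive rationals. Such states are dense in $\mathcal M$, so Lemma 2.4(i) gives existence in general. Uniqueness is Theorem 3.3.

(c) If $\mu_0^n\to\mu_0$, the solutions converge by Lemma 2.4(i) and uniqueness. Conversely, if the solutions converge, then the $\mu^n_0$ are bounded by Lemma 2.4(ii). Each of their limit points is the initial state of the limit solution. ∎

**Remark 3.5.** By the same approximation, data supported in $\mathbb N$ give solutions supported in $\mathbb N$. Comparing powers of $e^{-q}$ in (2.5) shows that these solve (1.1). Thus (1.1) is globally well posed for nonnegative data with $\sum i^{1/3}f_i<\infty$, in the class where this sum is locally bounded in time. This is precisely the condition that makes the loss term finite. For earlier well-posedness results under stronger moment conditions, see [18].

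## 4. Long-time dynamics

In this section the initial state is $(0,f_0,0)$, where
$$f_0\ne0,\qquad\int(1+x^{1/3})f_0<\infty,\qquad\Psi(q):=\int e_qf_0.$$
Every nonzero solution with $\gamma=0$ is of this type after a shift of time. We write $M_b(t)=M_b(f_t)$. Weak convergence of finite measures on $(0,\infty)$ means convergence against bounded continuous functions.

We say that $f_0$ *has index* $\rho\in(0,1]$ if $\Psi(yq)/\Psi(q)\to y^\rho$ as $q\to0$, for all $y>0$. By Karamata's Tauberian theorem [4], this holds if and only if $\int_{(0,x]}y\,f_0(dy)$ is regularly varying at infinity with exponent $1-\rho$. Since $\Psi$ is bounded, Potter's bounds [4] then give, for each $\varepsilon>0$, all large $s$ and all $q>0$,
$$\Psi(q/s)/\Psi(1/s)\le C_\varepsilon\max(q^{\rho-\varepsilon},q^{\rho+\varepsilon}).\tag{4.1}$$

### 4.1. The limit laws

For $\rho\in(1/3,1]$, let $\pi_\rho$ be the state with $\phi(q)=q^\rho$ and $\gamma=0$. Explicitly, $\pi_1=(1,0,0)$, and $\pi_\rho=(0,c_\rho x^{-1-\rho}dx,0)$ for $\rho<1$.

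This state is invariant under $TD_{T^{-1/\rho}}$ for every $T$. By uniqueness, the solution issuing from it is self-similar:
$$f_t=t^{-1}D_{t^{1/\rho}}F_\rho.$$
Here $F_\rho$ is a nonzero finite measure with $\int e_qF_\rho\sim q^\rho$ as $q\to0$. So $F_1$ has mass one, while $F_\rho((x,\infty))\sim x^{-\rho}/\Gamma(1-\rho)$ for $\rho<1$.

**Lemma 4.1.** *Let $f_0$ have index $\rho\in(1/3,1]$, and for large $t$ define $s(t)$ by $t\Psi(1/s(t))=1$. Then $tD_{1/s(t)}f_t\to F_\rho$ weakly. In particular, $tM_0(t)\to M_0(F_\rho)$.*

*Proof.* Put $\mu^T=\mu^{T,s(T)}$. Then $\phi^T(0,q)\to q^\rho$. By (4.1) and (2.4), $\int_{x>L}x^af_0^T\to0$ as $L\to\infty$, uniformly for large $T$. Hence the states $\mu_0^T$ are bounded and their limit points have no atom at infinity, so $\mu_0^T\to\pi_\rho$.

Theorem 3.4 gives $\mu_1^T\to(0,F_\rho,0)$. No clusters escape to infinity, because $\|\mu^T_1\|$ is bounded. None escape to zero, by (2.8). ∎

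**Lemma 4.2.** *Let $f_0$ have index $1/3$, and define $s(t)$ by $t\int m(x/s(t))f_0(dx)=1$. Then*
$$M_0(t)\sim\frac{\Psi(1/s(t))}{\Gamma(2/3)}=o(1/t),$$
*and $D_{1/s(t)}f_t/M_0(t)$ converges weakly to the Fréchet law with distribution function $\exp(-x^{-1/3})$.*

*Proof.* (a) Put $\mu^T=\mu^{T,s(T)}$ and $\epsilon_T=T\Psi(1/s(T))$. Then $s(T)\to\infty$, $\|\mu_0^T\|=1$ and $\phi^T(0,q)/\epsilon_T\to q^a$.

No state has $\phi=cq^a$ with $c>0$. So $\epsilon_T\to0$ and $\mu_0^T\to(0,0,1)$, which is a stationary solution. By Theorem 3.4 and (2.10), $\phi^T\to0$ and $\phi_+^T\to1$, uniformly on $0\le t\le1$ for each $q$.

(b) Let $\psi^T,\psi^T_-$ be the transforms of $g_t^T=f^T_t/\epsilon_T$. They satisfy
$$\partial_t\psi^T=-\phi^T\psi^T-\phi_+^T\psi_-^T,\qquad\psi^T\le C\max(q^{1/4},q^{1/2}),\tag{4.2}$$
where the bound comes from (4.1). Also
$$\psi^T_-(q)=\frac1{\Gamma(a)}\int_0^\infty\eta^{a-1}\big(\psi^T(q+\eta)-\psi^T(\eta)\big)d\eta.$$
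By concavity, the difference in the integrand is at most $\min(\psi^T(q),q\psi^T(\eta)/\eta)$, which supplies an integrable majorant.

Hence $\psi^T$ is equi-Lipschitz in $t$, and along a subsequence it converges pointwise. Limits of Bernstein functions are Bernstein functions [20], and the bound in (4.2) excludes constant and linear parts. So the limit is $\int e_qg_t$ for some measures $g_t$, and $\psi_-^T\to\int x^{-a}e_qg_t$.

Passing to the limit in (4.2) gives
$$g_t+x^{-a}\int_0^tg_{t'}\,dt'=c_ax^{-1-a}dx.$$
Thus $g_t=c_ax^{-1-a}\exp(-tx^{-a})\,dx$, and the whole family converges. The measure $g_1$ is $1/\Gamma(2/3)$ times the Fréchet law.

(c) It remains to exclude concentration at zero. For $q\ge1$ put $H(t)=\psi^T(t,2q)-\psi^T(t,q)=\int e^{-qx}e_qg^T_t$. For large $T$ we have $\phi_+^T(t,q)\ge\phi_+^T(t,1)\ge\frac12$. Splitting the integral at $x=q^{-1/2}$, we get from (4.2)
$$\frac{dH}{dt}\le-\frac12\int x^{-a}e^{-qx}e_qg_t^T\le-\frac12q^{1/6}\big(H-Cq^{1/2}e^{-\sqrt q}\big).$$
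Therefore $H(1)\le Cq^{1/2}\exp(-q^{1/6}/2)$. Summing over $q,2q,4q,\dots$ shows that $\int e^{-qx}g_1^T\to0$ as $q\to\infty$, uniformly for large $T$. Hence $M_0(g_1^T)\to M_0(g_1)$, and $g_1^T\to g_1$ weakly. ∎

### 4.2. Domains of attraction

For a probability measure $P$ on $(0,\infty)$, write
$$\varphi(p)=\int e_pP,\qquad\varphi_-(p)=\int x^{-a}e_pP,\qquad\mathcal Q(p)=\varphi(p)^2-\varphi_-(p)\int x^ae^{-px}P.$$

**Lemma 4.3.** *At most one triple $(z,A,B)\in\mathbb R^3$ satisfies*
$$\varphi=z\,p\varphi'+A\mathcal Q+B\varphi_-\qquad\text{for all }p>0.\tag{4.3}$$
*If (4.3) holds with $A=0$, then either $z=0$ and $P$ is a point mass, or $z,B>0$ and $P$ is proportional to $x^{-1-1/z}\exp(-3Bx^{-1/3}/z)\,dx$.*

*Proof.* (a) Let $A=0$. Divide (4.3) by $p$, invert the Laplace transform and differentiate in $x$. This gives $z\frac d{dx}(xP)=(Bx^{-a}-1)P$ in the sense of distributions. Since $P$ is finite, the second assertion follows.

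(b) The functions $p\varphi'$ and $\varphi_-$ are linearly independent, because the first is positive and tends to $0$ at infinity, while the second is positive and increasing. So two distinct triples would have distinct values of $A$. The line through them would then contain a triple with $A=0$ and one with $A\neq0$. In that case $P$ is as in (a), and $\mathcal Q$ lies in the span of $\varphi,p\varphi',\varphi_-$.

This is impossible for a point mass at $x_0$, since only $\mathcal Q$ contains the term $e^{-2px_0}$.

In the other case put $E=\int e^{-px}P$ and $E_\pm=\int x^{\pm a}e^{-px}P$. Since $z\neq0$, the span is contained in that of $1,E,E_-$. The latter span would therefore contain
$$1-2E-\mathcal Q=M_{-a}(P)E_+-E^2-E_+E_-.$$
But $0$ lies in the support of $P$, so $E_+\ll E\ll E_-\ll1$ as $p\to\infty$. Since $E^2\le E_+E_-$, the displayed function is asymptotic to $M_{-a}(P)E_+$. No combination of $1,E,E_-$ behaves in this way. ∎

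**Theorem 4.4.** *The following are equivalent.*

*(i) There are $s(t)>0$ and a probability measure $P$ on $(0,\infty)$ such that $D_{1/s(t)}f_t/M_0(t)\to P$ weakly as $t\to\infty$.*

*(ii) The datum $f_0$ has an index $\rho\in[1/3,1]$.*

*Up to dilation, $P=F_\rho/M_0(F_\rho)$ if $\rho>1/3$, and $P$ is the Fréchet law if $\rho=1/3$. In the first case $tM_0(t)\to M_0(F_\rho)>0$, and in the second $tM_0(t)\to0$.*

*Proof.* Lemmas 4.1 and 4.2 show that (ii) implies (i). They also identify $P$, since a limit in (i) is unique up to dilation. Assume now (i).

(a) *Change of variables.* After dilating $P$, we may assume that $s$ is defined by $\phi(t,1/s)=M_0/2$. Letting $q\to\infty$ in (2.5) gives $\dot M_0=-M_0^2-M_aM_{-a}$. We use $\tau=-\log M_0$ as time, so that
$$dt=\frac A{M_0}\,d\tau,\qquad A=\Big(1+\frac{M_aM_{-a}}{M_0^2}\Big)^{-1}\le1.$$
Both $t$ and $s$ are locally Lipschitz functions of $\tau$.

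Put $P_\tau=D_{1/s}f_t/M_0$, and let $\varphi^\tau,\varphi^\tau_-,\mathcal Q^\tau$ be the functions attached to $P_\tau$. Equation (2.5) becomes
$$\partial_\tau\varphi^\tau=\varphi^\tau-z\,p(\varphi^\tau)'-A\mathcal Q^\tau-B\varphi^\tau_-,\qquad z=\frac{d\log s}{d\tau},\quad B=AM_a(P_\tau).\tag{4.4}$$
By (i), the functions $\varphi^\tau,(\varphi^\tau)',\varphi_-^\tau,\mathcal Q^\tau$ converge to those attached to $P$. For large $\tau$, the coefficient $B\le1/M_{-a}(P_\tau)$ is bounded. So is $z$, as we see by setting $p=1$ in (4.4).

Average (4.4) over $[\tau,\tau+\ell]$ and let $\tau\to\infty$. By Lemma 4.3, the averages of $(z,A,B)$ converge, for every $\ell>0$, to one triple $(\bar z,\bar A,\bar B)$ satisfying (4.3). Consequently
$$\frac{s(\tau+\ell)}{s(\tau)}\to e^{\bar z\ell}\ \text{ locally uniformly in }\ell,\qquad tM_0=\int^\tau A(\tau')e^{\tau'-\tau}d\tau'\to\bar A.\tag{4.5}$$

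(b) *The case $\bar A>0$.* Return to the time $t$ and put $\mu^T=\mu^{T,s(T)}$. By (4.5),
$$\phi^T(t,q)\to\bar A\,t^{-1}\varphi(t^{\bar z}q),\qquad\int e^{-x}f^T_1\to\bar A\int e^{-x}P>0.$$
By Lemma 2.4(ii), the states $\mu_0^T$ are bounded for large $T$. By Theorem 3.4, each of their limit points has the transform
$$\Psi_*(q)=\lim_{t\downarrow0}\bar A\,t^{-1}\varphi(t^{\bar z}q).$$
This function is finite and positive. So $\bar z>0$ and $\Psi_*=cq^\rho$ with $\rho=1/\bar z$. Concavity gives $\rho\le1$, and (2.4) gives $\rho>1/3$.

Thus $T\Psi(q/s(T))\to cq^\rho$. Since $s$ is continuous and tends to infinity, $f_0$ has index $\rho$.

(c) *The case $\bar A=0$.* We first check that $M_a(t)\to0$. Choose $\lambda=\lambda(T)$ with $\|\mu_0^{T,\lambda}\|=1$. Lemmas 2.2 and 2.3 bound $M_a(f_1^{T,\lambda})$, so
$$M_a(T)\le\frac{C\lambda^a}T=C\int\min(x\lambda^{-2/3},x^a)f_0\to0.$$
Next, $M_0\,dt=A\,d\tau$ and $M_a\,dt=Bs^ad\tau$. The lower bound in (2.7), with $q\to\infty$, therefore gives
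$$M_a(t)\ge c\exp\Big(-2\int^\tau A\Big)=e^{-o(\tau)},\qquad M_a(t)\le2\int_\tau^\infty BM_0s^a\,d\tau'.$$
By (4.5), $M_0s^a=e^{(a\bar z-1+o(1))\tau}$, so these two bounds force $a\bar z\ge1$. On the other hand, $M_0s^a=M_a/M_a(P_\tau)$ is bounded, so $a\bar z\le1$.

Hence $\bar z=3$. By Lemma 4.3, $P$ is a dilate of the Fréchet law, and $\varphi(p)\sim cp^{1/3}$ as $p\to0$.

(d) We transfer this information to $\Psi$. By (2.3), $-\partial_t\phi\le2M_a\phi^{2/3}(qM_0)^{1/3}$. For large $t$ this gives
$$0\le\Psi(q)^{1/3}-\phi(t,q)^{1/3}\le Cq^{1/3}\Big(1+\int^\tau(sM_0)^{1/3}d\tau'\Big)\le C(qsM_0)^{1/3}.$$
The last step holds because the increments of $\log(sM_0)$ over unit $\tau$-intervals tend to $2$.

Take $q=p/s(t)$. All limit points of $\Psi(p/s(t))/M_0(t)$ as $t\to\infty$ lie between $\varphi(p)$ and $(\varphi(p)^{1/3}+Cp^{1/3})^3$. Both bounds are asymptotic to $cp^{1/3}$ as $p\to0$.

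For fixed $y$, the limit points of $\Psi(yq)/\Psi(q)$ as $q\to0$ are those of $\Psi(yp/s(t))/\Psi(p/s(t))$ as $t\to\infty$, whatever $p$ is. Letting $p\to0$ shows that they all equal $y^{1/3}$. So $f_0$ has index $1/3$. ∎

**Corollary 4.5.** *If $f_t=t^{-1}D_{c(t)}F$ is a solution with $\gamma=0$ and $F\neq0$, then $F$ is a dilate of $F_\rho$ for exactly one $\rho\in(1/3,1]$.*

*Proof.* Apply Theorem 4.4 to $f_{1+t}$. Its normalized shape is constant, and $tM_0\to M_0(F)>0$. Different values of $\rho$ give different behaviour of $\int e_qF_\rho$ as $q\to0$. ∎

**Remark 4.6.** A datum of finite mass $M$ has index $1$, with $s(t)\sim Mt$. The datum $f_i(0)=i^{-4/3}\log^{-2}(i+1)$ has index $1/3$, and Lemma 4.2 gives $\sum_if_i(t)\sim1/(t\log t)$. In this regime typical clusters no longer meet one another. They are absorbed by rare, much larger clusters, which act as the sedimentation term in (2.6).

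### 4.3. Solutions that do not settle

By Theorem 3.4, rescaled solutions converge exactly when their rescaled initial states do. The nonlinear scaling dynamics therefore reduces to the linear action $\mu_0\mapsto TD_{1/s}\mu_0$ on $\mathcal M$. We give two consequences. The second adapts Doeblin's construction of universal laws, as used in [15].

**Theorem 4.7.** *(i) Let $1/3<\rho<1$. Let $\mu$ be the solution of (1.1) with $f_0=\sum_{k\ge0}2^{-k\rho}\delta_{2^k}$. Then $\mu^{2^{n\rho},2^n}$ converges to a solution $\nu$ that satisfies $\nu^{2^\rho,2}=\nu$ but is not self-similar.*

*(ii) There is a solution $\mu$ of (1.1) such that every solution in the sense of Definition 2.1 is the limit, at all $t>0$, of a sequence $\mu^{T_n,s_n}$ with $T_n,s_n\to\infty$.*

*Proof.* (i) The rescaled initial states converge to $\sum_{k\in\mathbb Z}2^{-k\rho}\delta_{2^k}$. This state is invariant under $2^\rho D_{1/2}$, and it is not a dilate of any $\pi_{\rho'}$.

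(ii) Let $(\nu_n)$ list a countable dense set of finite sums of atoms at positive rationals, with each element repeated infinitely often. Choose integers $s_n$ such that $D_{s_n}\nu_n$ is supported in $\mathbb N$, and put $f_0=\sum_ns_n^{-1/2}D_{s_n}\nu_n$. Then
$$\big\|s_n^{1/2}D_{1/s_n}f_0-\nu_n\big\|\le\sum_{k<n}\Big(\frac{s_k}{s_n}\Big)^{1/2}M_1(\nu_k)+\sum_{k>n}\Big(\frac{s_n}{s_k}\Big)^{1/6}M_{1/3}(\nu_k).$$
If $s_n$ grows fast enough, then $M_{1/3}(f_0)<\infty$ and the right side tends to zero. Every state is then a limit point of $s_n^{1/2}D_{1/s_n}f_0$, and Theorem 3.4 applies with $T_n=s_n^{1/2}$. ∎

## 5. Conclusion

For the Brownian kernel, the tail of the initial datum decides the long-time behaviour. The possible limit shapes are the self-similar profiles $F_\rho$, $1/3<\rho\le1$, and the Fréchet law. Data without an index have no limit shape, and may approach periodic or dense orbits.

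Two inequalities carry the argument: the positivity in Lemma 3.1 and the lower bound in (2.7). Both use the algebraic form of (1.2). The convergence obtained is weak convergence of measures, without a rate. Other kernels, and the general linear processes of [2], are not treated here.
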